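\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{introtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Gd}{\check{G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
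\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\Spr}{\mathrm{Spr}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Lo}{\otimes^{\mathrm{L}}}

\title[Integral cohomology of Newton strata]{The integral cohomology of the Newton strata of some simple Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Under a large image hypothesis we compute, in every degree and with integral coefficients, the generic part of the cohomology of all Newton strata of the simple Shimura varieties of Kottwitz. The answer is the cohomology of a line bundle on the derived scheme of flags fixed by the Frobenius matrix of the associated Galois representation. It involves the conjugacy class of this matrix and not only its characteristic polynomial. We deduce an exact criterion for a stratum to have cohomology outside the middle degree, and we determine the lattice spanned by the cycles in the basic stratum. The proof combines the categorical local Langlands correspondence with Taylor--Wiles patching.
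\end{abstract}

\maketitle

\section*{Introduction}

The reduction modulo $p$ of a Shimura variety of PEL type is the union of its Newton strata $S_b$. In \cite{Kr1} Kret asked for a description of the cohomology of these strata, with the actions of Frobenius and of the Hecke algebra. For the Shimura varieties attached to division algebras he computed the alternating sum of the $\overline{\Q}_\ell$-cohomology of the basic stratum \cite{Kr1, Kr2}. His method is the trace formula, which sees neither the individual degrees nor the torsion.

In this article we determine the individual integral cohomology groups of all the strata of these varieties, in any signature, after localization at a maximal ideal of the Hecke algebra which is generic at $p$. The formula we find is not a function of the Satake parameters at $p$. It is a function of the \emph{matrix} of Frobenius in the Galois representation attached to the maximal ideal.

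We now state the result. Let $F = \cK F^+$ be the compositum of an imaginary quadratic field and a totally real field. Let $G$ be the group of unitary similitudes of a division algebra of dimension $n^2>1$ over $F$, and let $\Sh_K$ be the associated projective Shimura variety \cite{Ko}, of dimension $d$. Let $p>2$ be a prime of good reduction which splits in $\cK$. We write $\cT$ for the set of embeddings of $F$ in $\overline{\Q}$ over $\cK$, and $(s_\tau, n-s_\tau)$ for the signature at $\tau \in \cT$. An embedding of $\overline{\Q}$ in $\overline{\Q}_p$ partitions $\cT$ into subsets $\cT_\wp$, indexed by the places $\wp$ of $F^+$ above $p$. It also singles out a place of $F$ above each $\wp$, which we again call $\wp$. We put
\[
\Gd = \prod_{\wp | p} \GL_n, \qquad V = \bigotimes_{\wp | p}\ \bigotimes_{\tau \in \cT_\wp} \Lambda^{s_\tau},
\]
where $\Lambda^{s_\tau}$ is an exterior power of the standard representation of the factor $\wp$. The slopes of the stratum $S_b$ form a dominant rational weight $\nu_b$ of $\Gd$. It is at most the highest weight $\mu$ of $V$, with equality for the open stratum.

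Let $\ell \neq p$ be a prime. Let $O$ be the ring of integers of a sufficiently large finite extension of $\Q_\ell$, with uniformizer $\varpi$, and let $\cL$ be the local system of $O$-modules attached to a lattice in an irreducible algebraic representation of $G$. Let $\m$ be a maximal ideal of the Hecke algebra, including the operators at $p$, which occurs in the cohomology of $\Sh_K$. It has a residual Galois representation $\bar\rho$ of dimension $n$ over $F$. Write $\widetilde F$ for the Galois closure of $F$ and $q_\wp$ for the norm of $\wp$. We assume the following.
\begin{enumerate}
\item[(H1)] $\ell > 2n + [F^+:\Q]$, the prime $\ell$ splits in $\cK$, and $\ell \nmid \#\GL_n(\F_{q_\wp})$ for all $\wp | p$.
\item[(H2)] $\m$ is \emph{generic}: no two eigenvalues of $\bar\rho(\Frob_\wp)$ have ratio $q_\wp$, for any $\wp|p$.
\item[(H3)] The image of $\Gal(\overline{\Q}/\widetilde F)$ under the conjugates $(\bar\rho^\tau)_{\tau \in \cT}$ contains $\prod_{\tau} \SL_n(\F_\ell)$.
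\end{enumerate}
Repeated eigenvalues are allowed in (H2). Let $\TT$ be the image of the Hecke algebra in the endomorphisms of $H^d(\Sh_K, \cL)_\m$. Then $\bar\rho$ lifts to a representation $\rho$ over $\TT$, and there is a $\TT$-module $M$, free over $O$, with $H^d(\Sh_K, \cL)_\m = M \otimes_O V$ (Lemma \ref{galois}). Put
\[
\gamma = (\rho(\Frob_\wp))_{\wp | p} \in \Gd(\TT).
\]

A dominant weight $\nu$ of $\Gd$ defines a partial flag variety $\Fl_\nu$ over $O$ with an ample line bundle $\cO(\nu)$. Being a tuple of matrices, $\gamma$ defines a vector field on $\Fl_\nu \otimes \TT$, which vanishes at the flags fixed by $\gamma$. Contraction with this vector field gives a Koszul complex, and we set
\[
\Kos_\nu(M, \gamma) = \RG\big(\Fl_\nu,\ [\cdots \to \Omega^2 \to \Omega^1 \to \cO] \otimes \cO(-\nu) \otimes_O M\big),
\]
with $\Omega^j$ in degree $-j$. All varieties in characteristic $p$ are taken over $\overline{\F}_p$.

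\begin{introtheorem}[see Theorem \ref{main}]
Assume \textup{(H1)--(H3)}, and let $S_b$ be any Newton stratum. If some slope of $b$ is not an integer, then $\RG_c(S_b, \cL)_\m = 0$. If $\nu = \nu_b$ is integral, there is a Hecke equivariant isomorphism
\[
\RG_c(S_b, \cL)_\m[d] \ \cong\ \Kos_\nu(M, \gamma)^{\oplus \dim V(\nu)},
\]
where $V(\nu)$ is the weight space of weight $\nu$.
\end{introtheorem}

Here is the smallest interesting case. Take $n=2$, let $F^+$ be a quadratic field in which $p$ is inert, and let both signatures be $(1,1)$. Then $\Sh_K$ is a surface. For its ordinary locus the theorem gives
\begin{equation}\label{surface}
H^3_c(S_{\mathrm{ord}}, \cL)_\m \cong M/\mathfrak{c}M,
\end{equation}
where $\mathfrak{c} \subset \TT$ is the smallest ideal modulo which $\rho(\Frob_\wp)$ is scalar. So the cohomology of the ordinary locus distinguishes a scalar matrix from a Jordan block with the same eigenvalue. The ideal $\mathfrak{c}$ is an analogue of the index of $\Z[\Frob_p]$ in the endomorphism ring of an elliptic curve, which plays the same role in \cite{DT}.

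For arbitrary $n$ and signature we show that the cohomology of $S_b$ modulo $\varpi$ is concentrated in degree $d$ if and only if $\bar\rho(\Frob_\wp)$ is a regular matrix at each $\wp$ where $\nu$ is not minuscule (Corollary \ref{jordan}). We also compute the image of the integral cycle class map on the basic stratum (Corollary \ref{cycles}). Suppose for instance that the only indefinite signatures are $(1,n-1)$ and $(n-1,1)$, and that they lie above the same $\wp$. Then $V$ is a twist of the algebra of $n\times n$ matrices, and the basic cycles span exactly the polynomials in $\rho(\Frob_\wp)$.

We compare this with earlier work. For the varieties of Harris and Taylor the rational cohomology of the strata is known in each degree by work of Boyer \cite{Bo}. When $p$ splits completely in $F$, only the ordinary stratum has a generic part \cite{CS, Kos}. When the eigenvalues in (H2) are also distinct, Hamann and Lee \cite{HL} split the generic part of the cohomology according to the strata. In these last two cases our theorem adds little. Yang and Zhu \cite{YZ} proved that (H2) alone forces the cohomology of the whole variety into degree $d$. Our theorem shows that this fails for the strata, and says exactly how. The cycles in the basic stratum were studied in \cite{TX, HTX, XZ} through their intersection matrix. That matrix determines their rational span when the Satake parameter is general. It degenerates at repeated eigenvalues, and it does not determine the lattice they span. Finally, the local--global conjectures of Fargues \cite{Fa} and Zhu \cite[\S 4.7]{Zh1} predict that Igusa varieties are governed by the restriction of $\rho$ to $p$. Our formula is of the shape which Zhu's conjecture predicts for the Newton strata.

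The proof has two parts. The results of \cite{Zh2, YZ} let the endomorphisms of the vector bundle $V^\vee$ on the stack $\Gd/\Gd$ act on the homology of $\Sh_K$, as in \cite{XZ}. The cohomology of the strata can be read off from this action. The difficulty is that the Galois representation only tells us how \emph{one} of these endomorphisms acts, namely Frobenius. Our main new ingredient is a rigidity theorem (Theorem \ref{rigid}): in a versal family of matrices $\gamma$, the action of Frobenius alone determines the Newton filtration. We then produce such a family by the Taylor--Wiles method, applied to the complex filtered by the Newton strata. The idea that patched modules are pulled back from the stack of local parameters is explained in \cite{EGH}.

Our result does not settle Kret's question completely. We do not treat primes which are inert in $\cK$, nor ideals which are not generic. In particular the Steinberg and one-dimensional representations of \cite{Kr1} lie in the part of the cohomology that we leave aside. We use the preprints \cite{Zh2, YZ}, and Theorem \ref{input} states what we take from them.

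Section \ref{local} contains the local computations on $\Gd/\Gd$ and Section \ref{rigidity} the rigidity theorem. We prove the main theorem in Section \ref{global} and give the applications in Section \ref{applications}.

\tableofcontents

\section{Local computations}\label{local}

In this section we filter the bundle $V^\vee$ on $\Gd/\Gd$ by direct images of line bundles. Filtrations of this kind appear in \cite[\S 2]{YZ}. We need a precise integral form, which for general linear groups has a short proof.

\subsection{Notations}\label{localnotation}
Let $\F$ be the residue field of $O$ and $k$ its algebraic closure. We work over a ring $\Lambda$ equal to $O$ or $k$. Let $\Gd$ be a finite product of copies of $\GL_n$, with diagonal torus $T$ and Weyl group $W$. All sheaves on $\Gd$ are equivariant for conjugation. Let $V$ be the tensor product of a character of $\Gd$ and of $t$ exterior powers of standard representations, and let $\mu$ be its highest weight. The dual $V^\vee$ is of the same form. We assume $\ell > 2n+t$.

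The dominant weights $\nu \leq \mu$ lie in the lowest alcove. Hence $V$ is a direct sum of Weyl modules $V_\nu$, with the same multiplicities as in characteristic zero. These are Kostka numbers, so
\begin{equation}\label{generator}
V_\nu \text{ is a direct summand of } V \text{ for every dominant } \nu \leq \mu.
\end{equation}

For a single factor $\GL_n$, let $\nu^{(1)} > \nu^{(2)} > \cdots$ be the distinct entries of a dominant weight $\nu$. The variety $\Fl_\nu$ classifies flags whose successive quotients $E_1, E_2, \ldots$, starting from the bottom, have ranks equal to the multiplicities of these entries. We have $\cO(-\nu) = \bigotimes_i \det(E_i)^{\nu^{(i)}}$. For several factors we take products.

Let $Y_\nu \subset \Gd \times \Fl_\nu$ be the scheme of pairs $(g,x)$ with $gx=x$, and let $\pi \colon Y_\nu \to \Gd$ be the projection. The scheme $Y_\nu$ is smooth and irreducible. It is the zero locus of a regular section of the tangent bundle of $\Fl_\nu$, so the dualizing sheaf of $\pi$ is trivial. We put $C_\nu = R\pi_*\cO(\nu)$. By duality and the Koszul resolution, its derived dual is
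\begin{equation}\label{dual}
C_\nu^\vee = R\pi_*\cO(-\nu) = \Kos_\nu(\Lambda[\Gd], g),
\end{equation}
where $g$ is the universal element of $\Gd$. At a regular element of $T$ the fibre of $C_\nu$ is the sum of the characters $\eta^{-1}$ with $\eta \in W\nu$.

Put $Z = \Lambda[\Gd]^{\Gd} = \Lambda[T]^W$ and $Z_\nu = \Lambda[T]^{W_\nu}$. The ring $Z_\nu$ acts on $C_\nu$ through the characteristic polynomials of $g$ on the $E_i$. We use two standard facts.
\begin{enumerate}
\item[(a)] $R\pi_*\cO = \cO_{\Gd} \otimes_Z Z_\nu$, and this is a trivial bundle.
\item[(b)] If $\nu$ is minuscule then $C_\nu = V_\nu^\vee \otimes \cO_{\Gd}$.
\end{enumerate}
Both follow from the Koszul resolution. For (a), the vanishing of $H^i(\Fl_\nu, \Omega^j)$ for $i \neq j$ shows that $R\pi_*\cO$ is a vector bundle, and the two sides agree on the regular elements. For (b), on a Grassmannian $H^i(\Omega^j(1))$ vanishes unless $i=j=0$ \cite{LP}. This is a consequence of Bott's theorem, which holds for the weights involved because $\ell>2n$ \cite[II.5.5]{Ja}. By base change, (a) and (b) also hold for flags in the bundles $E_i$ over $Y_\nu$.

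\subsection{The filtration}
We write $\cV = V^\vee \otimes \cO_{\Gd}$. Number the dominant weights $\nu_1, \nu_2, \ldots$ below $\mu$ so that $\nu_i \leq \nu_j$ implies $i \leq j$.

\begin{proposition}\label{filtration}
The following statements hold.
\begin{enumerate}
\item[(i)] $C_\nu$ is a sheaf. It is torsion free of rank one over the normal ring $\Lambda[\Gd] \otimes_Z Z_\nu$.
\item[(ii)] $\RHom(C_\nu, C_{\nu'}) = 0$ unless $\nu' \leq \nu$, and $\RHom(C_\nu, C_\nu) = Z_\nu$.
\item[(iii)] $\Ext^i(\cV, \cV) = \Ext^i(\cV, C_\nu) = 0$ for $i>0$.
\item[(iv)] $\cV$ has a filtration $0 = \cF_0 \subset \cF_1 \subset \cdots$ with $\cF_j/\cF_{j-1} \cong C_{\nu_j}^{\oplus \dim V(\nu_j)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $\Gd = \GL_n$. On $Y_\nu$ the representation $(\Lambda^s)^\vee$ has a filtration with graded pieces $\bigotimes_i (\Lambda^{s_i}E_i)^\vee$, where $\sum s_i = s$. Let $\epsilon$ be the weight whose $i$-th block consists of $s_i$ ones followed by zeros. Then $\nu + \epsilon$ is dominant. By (b), the corresponding piece tensored with $\cO(\nu)$ is the direct image of $\cO(\nu+\epsilon)$ from a scheme of finer flags. By (a), its direct image on $\Gd$ is a sum of copies of $C_{\nu+\epsilon}$. Thus $(\Lambda^s)^\vee \otimes C_\nu$ is an iterated extension of complexes $C_{\nu+\epsilon}$. The last quotient is $C_{\nu+\omega_s}$, where $\omega_s$ is the fundamental weight, and all other pieces have $\epsilon < \omega_s$.

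By induction on the height of $\nu$, starting from the central weights, it follows that $C_\nu$ lies in degrees $\leq 0$. It is a derived direct image of a sheaf, so it lies in degree $0$. The rest of (i) follows from (a) and the smoothness of $Y_\nu$.

Let $U_\nu$ be the tensor product of exterior powers and a character which has highest weight $\nu$. We have shown that $U_\nu^\vee \otimes \cO$ surjects onto $C_\nu$, and that the kernel is an iterated extension of sheaves $C_{\nu''}$ with $\nu'' < \nu$. By (a), a sum of $\#W_{\nu'}$ copies of $\RHom(U_\nu^\vee \otimes \cO, C_{\nu'})$ is equal to
\[
\RG\big(\check B,\ U_\nu \otimes \nu'^{-1} \otimes \Lambda[\check B]\big),
\]
where $\check B$ is the upper triangular Borel subgroup. A character of $\check B$ has cohomology in degree $i$ only if it is a sum of at least $i$ positive roots, and the weights of $\Lambda[\check B]$ are sums of negative roots. So this complex vanishes unless $\nu' \leq \nu$, and for $\nu'=\nu$ it is $\Lambda[T]$. Statement (ii) follows by induction on $\nu$.

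The module $\Lambda[\Gd]$ has a good filtration \cite[II.4]{Ja}, so there are no higher extensions between bundles coming from tensor products of exterior powers. This gives (iii), again by induction on $\nu$.

Finally, $\cV$ is an iterated extension of sheaves $C_{\nu_j}$. By (ii) we have $\Ext^1(C_{\nu_i}, C_{\nu_j}) = 0$ for $i \leq j$, so the pieces can be sorted as in (iv). The multiplicities are read off at a regular element of $T$.
\end{proof}

Fix a positive integer $e_\wp$ for each factor of $\Gd$. The element $g^e = (g_\wp^{e_\wp})$ centralizes $g$. It therefore defines an automorphism $\Phi$ of every equivariant sheaf, and $\Phi$ commutes with all morphisms. On $C_{\nu_j}$ it acts through an element of $Z_{\nu_j}$ with minimal polynomial
\[
f_j(X) = \prod_{\eta \in W\nu_j} \big(X - \eta(g^e)^{-1}\big) \in Z[X].
\]
Over the fraction field of $Z$ these polynomials are separable and pairwise coprime, also when $\Lambda = k$. Since the $C_\nu$ are torsion free, we have
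\begin{equation}\label{kernel}
\cF_j = \ker\big((f_1 \cdots f_j)(\Phi) \colon \cV \to \cV\big).
\end{equation}

\section{A rigidity theorem}\label{rigidity}

In this section $\Lambda = k$. Fix $\bar\gamma \in \Gd(k)$. Let $\widehat Z$ be the completion of $Z$ at the image of $\bar\gamma$, let $\kappa$ be its fraction field, and put $\cX = (\Gd/\Gd) \otimes_Z \widehat Z$. Proposition \ref{filtration} remains valid on $\cX$ by flat base change. Let $B$ be a power series ring over the completed local ring of $\Gd$ at $\bar\gamma$. We write $E_B$ for the pull-back to $B$ of a sheaf $E$ on $\cX$.

Let $\cP$ be the category of direct summands of the bundles $\cV^{\oplus a}$ on $\cX$. By Proposition \ref{filtration}(iii), the thick subcategory $\cD$ of the derived category generated by $\cV$ is the bounded homotopy category of $\cP$.

By \eqref{kernel} every morphism in $\cP$ respects the filtrations, so every $E \in \cP$ has a filtration $\cF_jE$. By \eqref{generator} there is an idempotent $\varepsilon_j$ of $\cV$ with image $V_{\nu_j}^\vee \otimes \cO$. Comparing generic fibres gives an exact sequence
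\begin{equation}\label{top}
0 \to \varepsilon_j\cF_{j-1} \to \varepsilon_j\cV \to C_{\nu_j} \to 0 .
\end{equation}
By induction, all the sheaves $C_{\nu_j}$ and $\cF_j$ lie in $\cD$.

Now let $\sT$ be an additive $\widehat Z$-linear functor from $\cP$ to finite free $B$-modules. We extend it to $\cD$ by applying it to complexes term by term. We assume that for some $m$
\begin{equation}\label{hyp}
\text{there is a $B$-linear isomorphism } \sT(\cV) \cong \cV_B^{\oplus m} \text{ which carries } \sT(\Phi) \text{ to } \Phi .
\end{equation}
Nothing is assumed about the other endomorphisms of $\cV$.

\begin{theorem}\label{rigid}
For every $j$ the complex $\sT(\cF_j)$ has cohomology only in degree $0$, and this cohomology maps isomorphically onto the submodule $(\cF_j)_B^{\oplus m}$ of $\sT(\cV)$.
\end{theorem}

We first prove two lemmas. The algebra $\End(\cV) \otimes \kappa$ is a form of $\End_T(V^\vee)$. It is semisimple, and its centre is generated by $\Phi$.

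\begin{lemma}\label{characters}
Two objects of $\cP$ which become isomorphic over $\kappa$ are isomorphic.
\end{lemma}

\begin{proof}
The algebra $\End(\cV)$ is finite over the complete ring $\widehat Z$, so indecomposable objects of $\cP$ have local endomorphism rings. Let $E$ be indecomposable, and let $j$ be the largest index with $\gr_jE \neq 0$. We call $\gr_jE$ the top of $E$. By Proposition \ref{filtration}(iii), a morphism between the tops of two objects lifts to a morphism between the objects. Hence the top of $E$ is indecomposable and determines $E$.

By Proposition \ref{filtration}(ii), the top is the summand of $C_{\nu_j}$ cut out by one local factor of $Z_{\nu_j} \otimes_Z \widehat Z$. Different local factors give disjoint sets of weights in the geometric generic fibre. So the characters of the generic fibres of the indecomposable objects form a triangular system, and they are linearly independent.
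\end{proof}

For a prime $\mathfrak{q}$ of height one in $B$ and a complex $Y$ of $B$-modules with finitely generated torsion cohomology, put $\chi_{\mathfrak{q}}(Y) = \sum_i (-1)^i \operatorname{length} H^i(Y)_{\mathfrak{q}}$.

\begin{lemma}\label{divisor}
If $Y \in \cD$ vanishes over $\kappa$, then $\chi_{\mathfrak{q}}(\sT(Y)) = m\,\chi_{\mathfrak{q}}(Y_B)$.
\end{lemma}

\begin{proof}
Represent $Y$ by a complex over $\cP$ with differential $\partial$. Over $\kappa$ choose a contracting homotopy $h$ with $h^2=0$. Then $\partial+h \colon Y^{\mathrm{even}} \to Y^{\mathrm{odd}}$ is an isomorphism over $\kappa$. By Lemma \ref{characters} there is an isomorphism $a \colon Y^{\mathrm{odd}} \to Y^{\mathrm{even}}$ in $\cP$. Put $u = a(\partial+h)$. The numbers $\chi_{\mathfrak{q}}(\sT(Y))$ and $\chi_{\mathfrak{q}}(Y_B)$ are minus the valuations at $\mathfrak{q}$ of $\det \sT(u)$ and $\det u_B$.

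Over the fraction field of $B$, a module over $\End(\cV)$ is determined by the characteristic polynomial of $\Phi$. By \eqref{hyp} the functors $\sT$ and $E \mapsto E_B^{\oplus m}$ therefore become isomorphic over that field. Hence $\det \sT(u) = (\det u_B)^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Write $H = \sT(\cV) = \cV_B^{\oplus m}$ and $H_j = (\cF_j)_B^{\oplus m}$. By \eqref{kernel} and flatness, $H_j$ is the kernel of $(f_1\cdots f_j)(\Phi)$. So it is stable under $\sT(u)$ for every endomorphism $u$ of $\cV$.

The functor $\sT^*(E) = \sT(E^\vee)^\vee$ satisfies \eqref{hyp} for the dual bundle $\cV^\vee$. We number the dominant weights for $\cV^\vee$ as $-w_0\nu_1, -w_0\nu_2, \ldots$, where $w_0$ is the longest element of $W$. We write $\cF_j^* \subset \cV^\vee$ and $H_j^* \subset H^\vee$ for the corresponding filtrations. We prove the theorem for $\sT$ and $\sT^*$ together, by induction on $j$. Assume it for $j-1$, and put $C = C_{\nu_j}$ and $r = \dim V(\nu_j)$.

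\emph{Step 1: $\sT(\cF_j)$ is a submodule of $H_j$ with torsion quotient.} The operator $(f_1\cdots f_j)(\Phi)$ kills $\varepsilon_j\cV$, so $\varepsilon_jH = \varepsilon_jH_j$. By \eqref{top} and the induction hypothesis,
\begin{equation}\label{summand}
\sT(C) = \varepsilon_j(H_j/H_{j-1}).
\end{equation}
This is a module in degree $0$. It is a $\Phi$-stable direct summand of $C_B^{\oplus mr}$, hence torsion free. So $\sT(\cF_j)$ is an extension of torsion free modules. Over $\kappa$ the sheaf $\cF_j$ is the summand of $\cV$ cut out by a polynomial in $\Phi$. Hence $\sT(\cF_j) \to H$ is injective, with image in $H_j$ and of the same rank as $H_j$. The same argument applies to $\sT^*(\cF_j^*) \to H_j^*$.

\emph{Step 2: equality holds at each prime $\mathfrak{q}$ of height one.} Let $Y$ be the cone of the composition $\cF_j \to \cV \to (\cF_j^*)^\vee$, where the dual is derived. It lies in $\cD$ and vanishes over $\kappa$. Over the discrete valuation ring $B_{\mathfrak{q}}$, the complex $\sT(Y)$ is the cone of a map of lattices
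\[
\sT(\cF_j) \subset H_j \subset (H_j^*)^\vee \subset \sT^*(\cF_j^*)^\vee .
\]
The complex $Y_B^{\oplus m}$ is the cone of the middle inclusion. By Lemma \ref{divisor} the two cones have the same length. So the outer inclusions are equalities at $\mathfrak{q}$.

\emph{Step 3: equality holds everywhere.} The ring $Z_B = Z_{\nu_j} \otimes_Z B$ is finite and free over $B$. It is normal, by Proposition \ref{filtration}(i) and because $B$ is regular over $\Gd$. It is generically generated by $\Phi$, and $C_B$ is torsion free of rank one over it. Hence the $B$-linear endomorphisms of $C_B$ which commute with $\Phi$ are exactly the elements of $Z_B$.

It follows from \eqref{summand} that $\sT(C)$ is the tensor product of $C_B$ with a projective $Z_B$-module. By Step 1 this module has constant rank $m$, and it is free since $Z_B$ is semilocal. Therefore the map
\[
\sT(\cF_j/\cF_{j-1}) = \sT(C)^{\oplus r} \longrightarrow H_j/H_{j-1} = C_B^{\oplus mr}
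\]
is given by a square matrix over $Z_B$. By Step 2 its determinant lies in no prime of height one, so it is a unit. The same holds for $\sT^*$, and the induction is complete.
\end{proof}

\section{The Newton strata of some Shimura varieties associated to division algebras}\label{global}

\subsection{Notations and assumptions}
We return to the setting of the introduction and assume (H1)--(H3). The Shimura datum and its integral model are those of \cite[\S 3.1]{Kr1}, without the coprimality condition imposed there. The level $K = K_pK^p$ has $K_p$ hyperspecial and $K^p$ neat. By (H1) the pair $(\Gd, V)$ satisfies the assumptions of \S\ref{localnotation}.

Let $\Sigma$ be a finite set of primes with $\ell \in \Sigma$ and $p \notin \Sigma$, outside which $F$ is unramified and $K$ is hyperspecial. Our Hecke algebra is the spherical Hecke algebra over $O$ at the primes outside $\Sigma$ which split in $\cK$. The prime $p$ is among them. Its operators act on the cohomology of the strata through nearby cycles, because isogenies preserve the Newton polygon.

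Number the elements $b_1, b_2, \ldots$ of $B(G_{\Q_p},\mu)$ compatibly with the dominance order, so that $X_j = S_{b_1} \cup \cdots \cup S_{b_j}$ is closed. We now index the filtration of $\cV$ in the same way: $\cF_j/\cF_{j-1}$ is zero if $\nu_{b_j}$ is not integral, and is $C_\nu^{\oplus \dim V(\nu)}$ if $\nu = \nu_{b_j}$ is integral. In the first case we put $f_j=1$.

We also use the level $K' = IK^p$, where $I \subset K_p$ is an Iwahori subgroup. There the spherical algebra at $p$ acts as the centre of the Iwahori--Hecke algebra. Let $X_j'$ be the inverse image of $X_j$. By (H1) the index $[K_p:I]$ is prime to $\ell$. By proper base change,
\begin{equation}\label{iwahori}
\RG(X_j, \cL) \text{ is a direct summand of } \RG(X_j', R\Psi\cL),
\end{equation}
compatibly with $j$ and with the Hecke operators.

\subsection{Isocrystals and the Igusa sheaf}
Let $\cC$ be the category of finitely generated unipotent $k$-sheaves on the stack of $G_{\Q_p}$-isocrystals \cite{Zh2}. It has a semi-orthogonal decomposition. The pieces are the images under $i_{b*}$ of categories of representations of the automorphism groups $J_b$ of the isocrystals. For $Y \in \cC$ supported on $B(G_{\Q_p}, \mu)$ we write $Y_j = i_*i^!Y$, where $i$ is the inclusion of the closed subset $\{b_1, \ldots, b_j\}$.

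Let $\Loc$ be the stack of unipotent Langlands parameters of $G_{\Q_p}$. Let $\Spr$ be the direct image on $\Loc$ of the structure sheaf of the stack of parameters with a stable full flag.

\begin{theorem}[Zhu, Yang--Zhu]\label{input}
Assume $p>2$ and $\ell>n$. There is a fully faithful exact functor $\LL$ from $\cC$ to the derived category of coherent sheaves on $\Loc$, with the following properties.
\begin{enumerate}
\item[(i)] Let $\nu_b$ be integral, and let $I_b \subset J_b$ be an Iwahori subgroup. Up to a shift, $\LL(i_{b*}\operatorname{c-ind}_{I_b}^{J_b}k)$ is the direct image of the line bundle $\cO(\nu_b)$ from the stack of parameters with a stable full flag.
\item[(ii)] Let $P \in \cC$ be the direct image of the sheaf of nearby cycles on the stack of local shtukas of type $\mu$ and level $I$. Then $\LL(P) = V^\vee \otimes \Spr$. There is a sheaf $\mathfrak{I}_{K^p}$ on the stack of isocrystals, functorial in $K^p$, with
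\[
\RHom(P, \mathfrak{I}_{K^p}) = \RG(\Sh_{IK^p}, k)[d].
\]
The Hecke operators at $p$ are induced by the corresponding endomorphisms of $\Spr$. Up to a Tate twist, the Weil group acts through its tautological action on $V^\vee$.
\item[(iii)] The localization of $\RG(\Sh_{IK^p}, k)$ at a generic maximal ideal of the spherical algebra at $p$ is concentrated in degree $d$.
\end{enumerate}
\end{theorem}

The functor and (i) are in \cite{Zh2}, and are recalled in \cite[\S 3]{YZ}. Statements (ii) and (iii) are the main results of \cite{YZ}. The compatibility with the Hecke operators at $p$ is an identity of correspondences on local shtukas, extending \cite{Wu}. We have left a fixed character of the similitude factor out of the notation. We normalize parameters, composing with the Chevalley involution if necessary, so that $V$ describes cohomology and $V^\vee$ describes homology.

The sheaf $\mathfrak{I}_{K^p}$ is a direct image from the Igusa stack of \cite{DHKZ}, and the formula in (ii) is base change in the cartesian square of that paper. The same base change gives
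\begin{equation}\label{strata}
\RHom(P_j, \mathfrak{I}_{K^p}) = \RG(X_j', R\Psi k)[d].
\end{equation}
By functoriality in $K^p$ we may twist $\mathfrak{I}_{K^p}$ by a representation of a finite quotient of $K^p$. So (ii) and \eqref{strata} hold with $\cL \otimes k$ in place of $k$. The same is true of (iii), because cohomology with these coefficients is obtained from that of a finite \'etale cover both as derived invariants and as derived coinvariants. Hence $\RG(\Sh_{K'}, \cL)_\m$ and $\RG(\Sh_K, \cL)_\m$ are free $O$-modules in degree $d$.

Identify $Z$ with the spherical Hecke algebra of $\prod_\wp \GL_n(F_\wp)$, scaled so that it computes the characteristic polynomial of $\gamma$. Take for $\bar\gamma$ the reduction of $\gamma$. By (H1) and (H2) every parameter over $\widehat Z$ is unramified. So $\Loc \otimes_Z \widehat Z$ is the product of $\cX$ with the factor $\mathbb{G}_m/\mathbb{G}_m$ of the similitude. We pull sheaves back from $\cX$, and we replace $\cC$ by the idempotent completion of $\cC \otimes_Z \widehat Z$.

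\begin{lemma}\label{newton}
Over $\widehat Z$ we have $\LL(P_j) = \cF_j \otimes \Spr$, compatibly with the maps to $\LL(P) = \cV \otimes \Spr$.
\end{lemma}

\begin{proof}
By fact (a) of \S\ref{localnotation} the sheaf $\Spr$ is a trivial bundle, and the sheaf in Theorem \ref{input}(i) is a sum of copies of $C_{\nu_b}$. So the $j$-th graded piece of the filtration $\cF_\bullet \otimes \Spr$ lies in the image of $i_{b_j*}$. A semi-orthogonal decomposition gives only one such filtration.
\end{proof}

\subsection{Galois representations}
By base change \cite[\S VI.2]{HT}, \cite{La} and the Jacquet--Langlands correspondence, a cohomological automorphic representation $\pi$ of $G$ gives a Hecke character of $\cK$ and a conjugate self-dual discrete representation of $\GL_n(\mathbb{A}_F)$. The latter has a Galois representation $\rho_\pi$ satisfying local--global compatibility at all places \cite[Theorem 2.1.1]{BLGGT}. By the theorem of Kottwitz \cite{Ko}, the $\pi$-part of the alternating sum of the cohomology, restricted to $\widetilde F$, is a multiple of
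\[
r_\pi = \psi_\pi \otimes \bigotimes_{\tau \in \cT} \Lambda^{s_\tau}\rho_\pi^\tau .
\]
Here $\psi_\pi$ is a character whose values on Frobenius elements are Hecke eigenvalues. We choose between $\rho_\pi$ and its conjugate so that this formula holds. By (H3), the representations $\pi$ belonging to $\m$ have cuspidal base change. By (H2), those which occur at level $K'$ are unramified at $p$.

A \emph{Taylor--Wiles set} $Q$ is a finite set of places $v$ of $F$ with the following properties. They have degree one over $\Q$, and their residue characteristics $q_v$ are distinct and lie outside $\Sigma \cup \{p\}$. We have $q_v \equiv 1 \bmod \ell$, and $\bar\rho(\Frob_v)$ has distinct eigenvalues, which we order.

Let $K_0(Q)$ be the subgroup of $K$ with Iwahori level at $Q$. Let $\Delta_Q$ be the largest $\ell$-quotient of $\prod_{v\in Q} \F_{q_v}^\times$. Let $K_1(Q)$ be the kernel of the map $K_0(Q) \to \Delta_Q$ given by the last diagonal entries. At $v \in Q$ we replace the spherical operators by those of the diagonal torus, and the ordered eigenvalues define a maximal ideal $\m_Q$. For both complexes in \eqref{iwahori} we have
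\begin{equation}\label{levels}
\RG(\text{level } K_0(Q))_{\m_Q} \cong \RG(\text{level } K)_\m .
\end{equation}
This is proved as in \cite[Lemma 6.25]{KT}, and the proof uses only the Hecke action at $Q$. Indeed, modulo $\varpi$ the Iwahori--Hecke algebra at $v$ is $\F[\Z^n \rtimes \mathfrak{S}_n]$. In a module with regular central character, the $\mathfrak{S}_n$-invariants project isomorphically onto each generalized weight space.

Let $H_Q$ and $H_Q'$ be the $O$-duals of $H^d(\cL)_{\m_Q}$ at the levels $K_1(Q)$ and $K_1'(Q)$. Let $\TT_Q$ be the algebra generated by the spherical operators on $H'_Q$. It is reduced and flat over $O$, and $\TT_\emptyset = \TT$. By Carayol's theorem \cite{Ca} the $\rho_\pi$ come from a representation $\rho_Q$ over $\TT_Q$, and so the $r_\pi$ come from a representation $r_Q$ on $\TT_Q \otimes V$.

\begin{lemma}\label{galois}
There are $\TT_Q$-modules $N_Q$ and $N_Q'$ such that $H_Q = N_Q \otimes_{\TT_Q} r_Q^\vee$ and $H'_Q = N'_Q \otimes_{\TT_Q} r_Q^\vee$ as representations of $\Gal(\overline{\Q}/\widetilde F)$.
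\end{lemma}

\begin{proof}
By (H3) the representation $r_Q$ is residually absolutely irreducible. So the group algebra over $\TT_Q$ surjects onto $\End(\TT_Q \otimes V)$, and it suffices to show that the kernel kills $H^d$. As $H^d$ is torsion free, it suffices to show that each Hecke eigenspace in $H^d \otimes \overline{\Q}_\ell$ is a direct sum of copies of $r_\pi$. We follow the argument of Nekov\'a\v{r} \cite{Ne}.

By (H3) and \cite{Ma}, the Zariski closure of the image of each $\rho_\pi^\tau$ contains $\SL_n$. By (H3) the representations $\operatorname{ad}^0\rho_\pi^\tau$ are pairwise non-isomorphic. By Goursat's lemma the closure of the joint image contains $\prod_\tau \SL_n$. The weights of this group in $V$ are distinct.

Let $\mathbb{G}$ be the Zariski closure of the image of Galois on the eigenspace, and $\mathbb{U}$ its unipotent radical. By the congruence relation \cite{We} and Chebotarev's theorem, each element of $\mathbb{G}$ is killed by its characteristic polynomial on $V$. In a maximal torus of $\mathbb{G}$ choose an element $x$ with distinct eigenvalues on $V$. If $u \in \mathbb{U}$ centralizes the torus, then $xu$ is semisimple, so $u=1$. Thus $\operatorname{Lie}\mathbb{U}$ has no zero weight. But its irreducible subquotients occur in $\End(V)$, and every constituent of $\End(V)$ has a zero weight. So $\mathbb{U}=1$ and the eigenspace is semisimple.
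\end{proof}

We put $N = N_\emptyset$. The module $M$ of the introduction is $\Hom_O(N,O)$.

Fix a Frobenius element of $\widetilde F$ at $p$. Under $\rho^\tau$ with $\tau \in \cT_\wp$ it becomes a conjugate of $\gamma_\wp^{e_\wp}$, where $e_\wp$ is the residue degree of $\widetilde F$ over $F$ at $\wp$. Its image under the character $\psi$ is an invertible Hecke operator at $p$. We call $\Phi$ the action of this Frobenius element on homology, normalized by removing that operator. Lemma \ref{galois} then says that $H_Q = N_Q \otimes_{O[\Gd]} \cV$, with $\Phi$ acting as in Section \ref{local}. The same holds for $H'_Q$.

\subsection{Patching}
Let $A$ be the completed local ring of $\Gd$ over $O$ at $\bar\gamma$. It is the ring of unramified liftings of $\bar\rho$ at the places $\wp$.

We consider polarized deformations of $\bar\rho$ as in \cite[\S 2]{CHT}, framed at the set $\Sigma^+$ of places of $F^+$ above $\Sigma \cup \{p\}$. We impose the following local conditions.
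\begin{itemize}
\item At $p$ the liftings are unramified.
\item At $\ell$ they are potentially semistable, of the Hodge type given by $\cL$ and of one of the finitely many inertial types allowed by $K$.
\item At the other places we take the $O$-flat quotient of the full lifting ring.
\end{itemize}
The completed tensor product of the local lifting rings is of the form $R^{\mathrm{loc}} = R_1 \widehat\otimes_O A$. By \cite{Ki, BG} it has dimension $1 + n^2\#\Sigma^+ + \delta$, where $\delta = [F^+:\Q]n(n-1)/2$.

The image of $\bar\rho$ over $F(\zeta_\ell)$ is adequate because $\ell \geq 2n+2$ \cite[Appendix]{Th}. It contains $\SL_n(\F_\ell)$, so it is big in the sense of \cite{CHT}, and the elements required in that definition can be taken regular semisimple. By \cite[Proposition 2.5.9]{CHT} there is an integer $r$ and, for each $a \geq 1$, a Taylor--Wiles set $Q_a$ of size $r$ with $q_v \equiv 1 \bmod \ell^a$, whose framed deformation ring is a quotient of
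\[
R_\infty = R^{\mathrm{loc}}[[x_1, \ldots, x_{r-\delta}]].
\]
Two remarks on this reference are needed. The sign condition in it holds by \cite{BC}. The places of $\Sigma^+$ are assumed there to split in $F$, but this plays no role in the count, since all of them are framed.

Let $S_\infty$ be the power series ring over $O$ in the $r$ diamond variables and the $n^2\#\Sigma^+$ framing variables. Then $\dim S_\infty = \dim R_\infty$.

We patch along a non-principal ultrafilter, as in \cite{GN}. Take a sequence of perfect complexes over the rings $O[\Delta_{Q_a}]$, with minimal representatives of bounded size. Adjoin the framing variables, take the ultraproduct modulo each open ideal of $S_\infty$, and pass to the limit. The result is a perfect complex over $S_\infty$. This construction is functorial and preserves exact triangles.

We apply it to the $O$-duals of the two complexes in \eqref{iwahori}, at level $K_1(Q_a)$, localized at $\m_{Q_a}$ and shifted by $d$. The required bound is given by \eqref{levels}. We obtain complexes $D_j$ and $D_j'$, with $D_j$ a summand of $D'_j$. They carry actions of $Z$ and $\Phi$, and
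\begin{equation}\label{descent}
D_j \Lo_{S_\infty} O = \RHom_O\big(\RG(X_j, \cL)_\m[d], O\big).
\end{equation}
For the last index $j$ these complexes are finite free $S_\infty$-modules $H_\infty$ and $H_\infty'$.

\begin{proposition}\label{patched}
There are $R_\infty$-modules $N_\infty$ and $N'_\infty$ with
\[
H_\infty = N_\infty \otimes_A \cV_A, \qquad H'_\infty = N'_\infty \otimes_A \cV_A,
\]
compatibly with $Z$ and $\Phi$. They are finite and free over $S_\infty$, and also over a power series ring $A[[y_1, \ldots, y_c]]$. We have $N_\infty \otimes_{S_\infty} O = N$.
\end{proposition}

\begin{proof}
The framings identify the decompositions of Lemma \ref{galois} with tensor products over $A$, and we patch these. The ring $S_\infty$ acts through $R_\infty$ by local--global compatibility at $Q_a$. The modules $N_\infty$ and $N'_\infty$ are summands of free $S_\infty$-modules, so their depth is $\dim R_\infty$. The element $\varpi$ and the coordinates of $A$ are part of a system of parameters of $R_\infty$. Complete this system by $y_1, \ldots, y_c$ and apply the Auslander--Buchsbaum formula.
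\end{proof}

\subsection{The cohomology of the strata}

\begin{theorem}\label{main}
Assume \textup{(H1)--(H3)}. For every $j$ there is an isomorphism
\[
\RHom_O\big(\RG(X_j, \cL)_\m[d], O\big) \cong N \Lo_{O[\Gd]} \cF_j
\]
in the derived category of $O$-modules, where $O[\Gd]$ acts on $N$ through $\gamma$. These isomorphisms commute with the maps for varying $j$, with $\Phi$, and with each Hecke operator. Consequently $\RG_c(S_b, \cL)_\m$ vanishes if $\nu_b$ is not integral, and if $\nu = \nu_b$ is integral then
\[
\RG_c(S_b, \cL)_\m[d] \cong \big(M \Lo_{O[\Gd]} C_\nu^\vee\big)^{\oplus \dim V(\nu)} = \Kos_\nu(M, \gamma)^{\oplus \dim V(\nu)}.
\]
\end{theorem}

\begin{proof}
We write $\cF_j$ also for its pull-back to $A$. Since $N_\infty$ is flat over $A$, the module $N_\infty \otimes_A \cF_j$ is the kernel of $\phi = (f_1 \cdots f_j)(\Phi)$ on $H_\infty$. The same is true modulo $\varpi$, and for $H'_\infty$. We will show that
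\begin{equation}\label{claim}
D_j \longrightarrow H_\infty \text{ identifies } D_j \text{ with } N_\infty \otimes_A \cF_j .
\end{equation}

\emph{Step 1: the claim modulo $\varpi$.} For $Y \in \cD$ consider the duals of the complexes $\RHom(Y \otimes \Spr, \mathfrak{I})_{\m_{Q_a}}$, where $\mathfrak{I}$ is the Igusa sheaf of level $K_1(Q_a)$ twisted by $\cL$. The object $Y$ is built from summands of $\cV$ by finitely many cones. So these complexes are perfect of bounded size over the group rings of the $\Delta_{Q_a}$, and we can patch them. (We patch over a finite subfield of $k$ over which $Y$ is defined, and then extend scalars.) This gives an exact functor on $\cD$. By Lemma \ref{newton} and \eqref{strata} it sends the map $\cF_j \to \cV$ to $D_j' \Lo_O k \to H'_\infty \otimes_O k$, with completed tensor products.

On $\cP$ this functor takes values in degree $0$. Let $\sT$ be its restriction to $\cP$. Its cohomology on any $Y \in \cD$ is then that of $\sT(Y)$. The morphisms of $\cP$ commute with the framing variables and with the Hecke operators away from $p$. By Chebotarev's theorem they therefore commute with $R_\infty$.

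Take $B = A[[y_1, \ldots, y_c]] \widehat\otimes_O k$. By Theorem \ref{input}(ii) and Proposition \ref{patched}, $\sT$ is a $\widehat Z$-linear functor to finite free $B$-modules which satisfies \eqref{hyp}. Theorem \ref{rigid} shows that $D_j' \Lo_O \F$ is the kernel of $\phi$ on $H_\infty'/\varpi$. Passing to the direct summand, we find that $D_j \Lo_O \F$ is the kernel of $\phi$ on $H_\infty/\varpi$.

\emph{Step 2: the integral claim.} By Step 1 and Nakayama's lemma, $D_j$ is an $O$-flat module in degree $0$. It injects into $H_\infty$ with $O$-flat quotient, and $\phi D_j \subset \varpi D_j$.

Let $\Delta \in Z$ be the resultant of $f_1 \cdots f_j$ and the product of the remaining $f_i$. It is non-zero modulo $\varpi$. The product of all the $f_i(\Phi)$ kills $H_\infty$, so $\Delta\phi = \beta\phi^2$ on $H_\infty$ for some $\beta \in Z[\Phi]$. Hence $\Delta \phi D_j \subset \varpi \phi D_j$, and so $\Delta^i \phi D_j \subset \varpi^i H_\infty$ for all $i$. But $\Delta$ is not a zero divisor on $H_\infty/\varpi^i$, by flatness over $A$. Thus $\phi D_j=0$, that is, $D_j \subset N_\infty \otimes_A \cF_j$. The two modules agree modulo $\varpi$, which proves \eqref{claim}.

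\emph{Step 3: descent.} By \eqref{claim} and Proposition \ref{patched},
\[
D_j \Lo_{S_\infty} O = (N_\infty \Lo_A \cF_j) \Lo_{S_\infty} O = N \Lo_A \cF_j .
\]
With \eqref{descent} this is the first assertion. The $D_j$ are submodules of $H_\infty$, so the maps between them and the operators on them are determined by what happens on $H_\infty$. This gives the compatibilities.

For $b=b_j$ the dual of $\RG_c(S_b, \cL)_\m[d]$ is $(D_j/D_{j-1}) \Lo_{S_\infty} O = N \Lo_A (\cF_j/\cF_{j-1})$. Dualizing and using \eqref{dual} gives the last formula.
\end{proof}

\section{Applications}\label{applications}

We keep the hypotheses (H1)--(H3).

\subsection{The Jordan type of Frobenius}
A matrix is \emph{regular} if its minimal polynomial has degree $n$. A dominant weight of $\GL_n$ is \emph{minuscule} if its entries differ by at most $1$.

\begin{corollary}\label{jordan}
Let $\nu = \nu_b$ be integral.
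\begin{enumerate}
\item[(i)] The groups $H^i_c(S_b, \cL)_\m$ and $H^i_c(S_b, \cL/\varpi)_\m$ vanish unless $d \leq i \leq d + \dim \Fl_\nu^{\bar\gamma}$.
\item[(ii)] Each of these two families of groups is concentrated in degree $d$ if and only if $\bar\rho(\Frob_\wp)$ is regular for every $\wp$ at which $\nu$ is not minuscule.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $h$ be the projective dimension of $C_\nu$ over $A$. Then $C_\nu^\vee$ is a minimal complex of free modules in degrees $0, \ldots, h$. By Nakayama's lemma its tensor product with $M$ or $M/\varpi$ has non-zero cohomology in degree $h$. By \eqref{dual}, $h$ is the top degree of $R\pi_*\cO(-\nu)$ at $\bar\gamma$. This is at most the dimension of the fibre $\Fl_\nu^{\bar\gamma}$, which proves (i).

For (ii) we must decide when $h=0$. The number $h$ is additive over the factors of $\Gd$, so we may assume $\Gd = \GL_n$, and we may work over $k$. If $\nu$ is minuscule then $h=0$ by fact (b) of \S\ref{localnotation}. If $\bar\gamma$ is regular then its fibre is finite, and again $h=0$.

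Suppose that the extreme entries of $\nu$ differ by $a \geq 2$. Take a semisimple element with exactly $n-1$ distinct eigenvalues. Its fibre is a disjoint union of points and projective lines, and on one of these lines $\cO(-\nu)$ has degree $-a$. So $R^1\pi_*\cO(-\nu)$ is non-zero there, and $C_\nu$ is not locally free. Such elements are dense in the set of non-regular elements, and the locus where $C_\nu$ is not locally free is closed. Hence $h>0$ at every non-regular element.
\end{proof}

\begin{example}
Let $n=2$, suppose that $p$ is inert in $F^+$, and let the two slopes of $\nu$ differ by $a \geq 1$. Then $\Fl_\nu = \mathbb{P}^1$. The complex $\Kos_\nu(M,\gamma)$ is $M^{a+1} \to M^{a-1}$ in degrees $0$ and $1$. Its differential is the transpose of multiplication by the binary quadratic form $x \mapsto \det(x, \gamma x)$. The coefficients of this form generate the ideal $\mathfrak{c}$ of the introduction, so the case $a=2$ gives \eqref{surface}. If $\TT=O$ and $\mathfrak{c} \neq 0$, then for every $a$
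\[
H^d_c(S_b, \cL)_\m \cong M^{\oplus 2\dim V(\nu)}, \qquad H^{d+1}_c(S_b, \cL)_\m \cong (M/\mathfrak{c}M)^{\oplus (a-1)\dim V(\nu)}.
\]
\end{example}

\subsection{Cycles in the basic stratum}
Suppose that the basic element $b_1$ has integral slopes, so that $\nu_1 = \nu_{b_1}$ is a character of $\Gd$. The basic stratum $X_1$ then has dimension $d/2$ \cite{XZ}. Write $H_d$ for the $O$-dual of $H^d(\cL)_\m$. The map $H_d(X_1) \to H_d(\Sh_K) = N \otimes V^\vee$ is the cycle class map on the irreducible components of $X_1$.

\begin{corollary}\label{cycles}
The image of the cycle class map is spanned by the elements $x \otimes \theta(\gamma)$, where $x \in N$ and $\theta$ runs over the conjugation equivariant morphisms $\Gd \to V^\vee \otimes \nu_1$.

Suppose that the only indefinite signatures are $(1,n-1)$ and $(n-1,1)$, and that they belong to the same $\cT_\wp$. Then $H_d(\Sh_K) = N \otimes \mathrm{Mat}_n$, and the cycle class map is
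\[
N^{\oplus n} \longrightarrow N \otimes \mathrm{Mat}_n, \qquad (x_0, \ldots, x_{n-1}) \longmapsto \sum_i x_i \otimes \rho(\Frob_\wp)^i .
\]
\end{corollary}

\begin{proof}
The sheaf $C_{\nu_1}$ is the line bundle $\nu_1^{-1} \otimes \cO$. By Proposition \ref{filtration}(ii) we have $\cF_1 = C_{\nu_1} \otimes_Z \Hom(C_{\nu_1}, \cV)$. The first statement is therefore Theorem \ref{main} for $j=1$.

In the special case $V^\vee \otimes \nu_1 = \mathrm{Mat}_n$. The equivariant morphisms $\GL_n \to \mathrm{Mat}_n$ form a free module over the invariant functions with basis $1, g, \ldots, g^{n-1}$, as one sees by restricting them to companion matrices.
\end{proof}

In this special case $\Phi$ acts by conjugation by a power of $\rho(\Frob_\wp)$. So the matrices which commute with $\rho(\Frob_\wp)$ give Tate classes. The cycle class map is injective with $O$-torsion free cokernel exactly when $\bar\rho(\Frob_\wp)$ is regular. On the $\pi$-part of the rational homology it is injective exactly when $\rho_\pi(\Frob_\wp)$ is regular. For distinct Satake parameters this agrees with \cite{HTX}. If instead $\rho_\pi(\Frob_\wp)$ is semisimple with a repeated eigenvalue, its commutant is larger than the algebra it generates, and the basic stratum does not account for all Tate classes.

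\end{document}
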